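\documentclass[11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand\Defn[1]{\textbf{#1}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\K{\mathcal{K}}
\newcommand\Av{\mathcal{A}}
\newcommand\Hit{\mathcal{H}}
\DeclareMathOperator{\Tv}{Tv}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title[Sierksma's bound and colorful simplicial depth]{Sierksma's bound,
colorful simplicial depth, and the Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

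\begin{document}

\begin{abstract}
    Sierksma conjectured in 1979 that any $(r-1)(d+1)+1$ points in $\R^d$ have
    at least $((r-1)!)^d$ Tverberg partitions into $r$ parts. For large $r$ and
    $d$, the known lower bounds are roughly the square root of this number. We
    prove the lower bound $((r-1)!/\sqrt{r})^d$ for every prime power $r$, even
    for continuous maps. For arbitrary $r$ we prove Sierksma's bound up to a
    factor $e^{o(r)d}$, which determines the asymptotic growth rate of the
    minimal number of Tverberg partitions. We also give a tight lower bound on
    the colorful simplicial depth of symmetric configurations. The proofs
    combine the polynomial method with the Lefschetz theorem of Goresky and
    MacPherson.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Radon's theorem splits any $d+2$ points in $\R^d$ into two parts with
intersecting convex hulls. In 1966, Tverberg~\cite{Tverberg} found the version
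for any number of parts.

\begin{thm}[Tverberg's Theorem]
    Let $r \ge 2$ and $d \ge 1$. Every set $X$ of $n = (r-1)(d+1)+1$ points in
    $\R^d$ can be partitioned into $r$ parts whose convex hulls have a common
    point.
\end{thm}

Such a partition is a \Defn{Tverberg partition}. We write $\Tv(X)$ for their
number, with the parts unordered, and $\Tv_r(d)$ for the minimum of $\Tv(X)$
over all $X$. More generally, a Tverberg partition of a continuous map
$f : \Delta_{n-1} \to \R^d$ is a partition of the $n$ vertices of the simplex
into $r$ parts such that the images of the corresponding faces have a common
point. Their number is $\Tv(f)$.

Place $r-1$ points close to each vertex of a $d$-simplex, and one point at its
center. In a Tverberg partition of this set the center is a part by itself and
every other part has one point from each cluster. Hence
$\Tv_r(d) \le ((r-1)!)^d$. Sierksma asked whether this example is extremal.

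\begin{conj}[Sierksma~\cite{Sierksma}]\label{conj:sierksma}
    For all $r \ge 2$ and $d \ge 1$, $\Tv_r(d) = ((r-1)!)^d$.
\end{conj}

This is known as the Dutch cheese problem; see~\cite[Sect.~4.1]{BS}. The value
$((r-1)!)^d$ is attained by many other configurations~\cite{BLN,White}, and the
conjecture holds for $(r,d) = (3,2)$~\cite{HellConstraints,Soberon}. For
$r = p^k$ a prime power, the bound
\begin{equation}\label{eq:VZ}
    \Tv(f) \ \ge \ \frac{1}{(r-1)!}
    \Bigl(\frac{r}{k+1}\Bigr)^{\lceil (r-1)(d+1)/2 \rceil}
\end{equation}
is due to Vu\'ci\'c and \v{Z}ivaljevi\'c~\cite{VZ} for $k=1$ and to
Hell~\cite{HellPrimePower} in general. For arbitrary $r$,
Hell~\cite{HellBirch} proved $\Tv_r(d) \ge (r-d)!$, and recently M.~and
P.~Blagojevi\'c~\cite{BB} obtained bounds of the form~\eqref{eq:VZ}. The best
of these bounds grow with $d$ at the rate $((r-1)!)^{1/2+o(1)}$, whereas
Conjecture~\ref{conj:sierksma} predicts the rate $(r-1)!$.

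\subsection{Lower bounds on the number of Tverberg partitions}
Our main result is that, for prime powers, Sierksma's bound is correct up to a
factor of $\sqrt{r}$ per dimension.

\begin{thm}\label{thm:primepower}
    Let $r$ be a prime power, $d \ge 1$, and $n = (r-1)(d+1)+1$. Every
    continuous map $f : \Delta_{n-1} \to \R^d$ satisfies
    \[
        \Tv(f) \ \ge \ \Bigl(\frac{r}{e}\Bigr)^{(r-1)d}
        \ \ge \ \biggl(\frac{(r-1)!}{\sqrt{r}}\biggr)^{d}.
    \]
\end{thm}

In particular, $((r-2)!)^d \le \Tv_r(d) \le ((r-1)!)^d$ for all prime powers
$r \ge 3$, and in fixed dimension the remaining gap is polynomial in $r$. For
$r = 7$, say, the growth rate in $d$ is about $43$ in~\eqref{eq:VZ}, about $292$
in Theorem~\ref{thm:primepower}, and $720$ in Conjecture~\ref{conj:sierksma}.
For $r = 3$ the rate in~\eqref{eq:VZ} remains the better one.

If $r$ is not a prime power, a continuous map may have no Tverberg partition at
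all~\cite{BFZ}. For point sets we obtain a bound for every $r$.

\begin{thm}\label{thm:all}
    Let $r \ge 2$ and $d \ge 1$, let $q \le r$ be a prime power, and set
    $s = r-q$. Then
    \[
        \Tv_r(d) \ \ge \ q^{(q-1)d}\, e^{-(r-1)d-s}
        \ \ge \ \biggl(\frac{(r-1)!}{\sqrt{r}\,(e^2 r)^{s}}\biggr)^{d}.
    \]
\end{thm}

Baker, Harman, and Pintz~\cite{BHP} showed that for large $r$ there is a prime
between $r - r^{0.525}$ and $r$. So Conjecture~\ref{conj:sierksma} holds
asymptotically, with the correct constant.

\begin{cor}\label{cor:asymptotic}
    There is an absolute constant $c$ such that for all $r \ge 2$ and $d \ge 1$
    \[
        (r-1)!\; e^{-c\, r^{0.525}\log r} \ \le \ \Tv_r(d)^{1/d} \ \le \ (r-1)!.
    \]
    In particular, $\Tv_r(d) = \bigl((1+o(1))\, r/e\bigr)^{(r-1)d}$ as
    $r \to \infty$, uniformly in $d$.
\end{cor}

We do not prove Conjecture~\ref{conj:sierksma} in its exact form. The missing
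factor is discussed at the end of Section~\ref{sec:tverberg}.

\subsection{Colorful simplicial depth of symmetric configurations}
Given $n$ color classes in $\R^{n-1}$, the \Defn{colorful simplicial depth}
counts the ways of picking one point of each color so that the origin lies in
the convex hull~\cite{DHST}. It is positive if the convex hull of every class
contains the origin~\cite{Barany}. Sarkaria's tensor
construction~\cite{Sarkaria} turns a point set $X$ into a colorful
configuration of depth $r!\Tv(X)$. Thus Conjecture~\ref{conj:sierksma} asks for
a lower bound on colorful simplicial depth.

For general configurations both extremes are understood. Adiprasito, Brinkmann,
Padrol, Pat\'ak, Pat\'akov\'a, and Sanyal~\cite{ABPPPS} determined the maximal
depth by studying the topology of the \emph{avoiding complex}, which consists
of the colorful simplices that miss the origin. Sarrabezolles~\cite{Sarrabezolles}
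proved that the minimal depth for $n$ classes of $n$ points, each with the
origin in the interior of its convex hull, is only $1+(n-1)^2$. Sarkaria's
configurations, however, have symmetries, and these force a far larger depth.
Write $G^{*n}$ for the $n$-fold join of a finite group $G$, a simplicial complex
with $|G|^n$ facets.

\begin{thm}\label{thm:depth}
    Let $G = (\Z_p)^k$ have order $q = p^k$, let $n \ge 2$, and let $W$ be a
    real representation of $G$ of dimension $n-1$ without nonzero fixed
    vectors. For every $G$-equivariant continuous map $\Phi : G^{*n} \to W$, at
    least
    \[
        \frac{n!}{n^n}\, q^n
    \]
    facets contain a zero of $\Phi$. In particular, this is a lower bound on
    the colorful simplicial depth of any $n$ orbits $(g x_i)_{g \in G}$ in $W$.
\end{thm}

The bound is attained whenever $n$ divides $q$.

\begin{example}\label{ex:tight}
    Let $G \to H$ be a surjective homomorphism with $|H| = n$. Then $G$ permutes
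    the vertices of a regular simplex in $\R^{n-1}$, centered at the origin and
    indexed by $H$. Let every color class be the orbit of a vertex, so that each
    vertex occurs $q/n$ times in it. A colorful simplex contains the origin if
    and only if it uses all $n$ vertices. The depth is therefore
    $n!\,(q/n)^n$. For $q = n$, symmetry thus raises the minimal depth from
    $1+(n-1)^2$ to exactly $n!$.
\end{example}

\subsection{Avoiding complexes and the Lefschetz theorem}
The bound~\eqref{eq:VZ} and the bounds in~\cite{BB} are proved by covering the
complex of colorful simplices with explicit subcomplexes, each of which must
contain a solution. We argue in the opposite direction. Theorem~\ref{thm:avoid}
says that \emph{any} set of colorful simplices of density below $n!/n^n$ can be
avoided by a continuous family with $n-1$ parameters. Too few solutions would
then contradict a theorem of Borsuk--Ulam type.

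To prove it, we model the vertices of the complex by hyperplanes in $\C^n$, so
that facets become grid points. By a dimension count, some polynomial of
relatively low degree vanishes to high order at all forbidden grid points.
Dividing it by the equations of the hyperplanes gives a rational function that
is large only close to the hyperplanes, and only in a way that selects a
permitted face. The Lefschetz theorem moves any family with $n-1$ parameters
into the region where this function is large.

Several ingredients have a history. Trading volume for multiplicity at the
threshold $n^n$ is a standard device in birational
geometry~\cite[Sect.~10.4]{Lazarsfeld}, and it is related to the method of
multiplicities in combinatorics~\cite{DKSS}. Lefschetz-type theorems are known
to constrain the dual complexes of ample divisors~\cite{Payne}. The idea of
contracting a family of sparse sets of simplices goes back to
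Gromov~\cite{Gromov}. Finally, for $r$ not a prime power we let a $p$-group act
with fixed labels and treat the fixed directions by convexity, as is done
in~\cite{BB}.

\section{Avoiding a sparse set of colorful simplices}\label{sec:avoid}

Fix $n \ge 2$ and a finite set $V$ of \Defn{labels}. The \Defn{colorful
complex} is the join $\K = V^{*n}$. Its vertices are the pairs $(i,v)$ of a
color $i \in [n] = \{1,\dots,n\}$ and a label $v \in V$, and its faces are the
sets with at most one vertex of each color. We identify the facets with the
elements of $V^n$ and write the points of $\K$ as convex combinations
$\sum_i t_i\,(i,v_i)$. For $\Hit \subseteq V^n$, the \Defn{avoiding complex}
$\Av(\Hit)$ consists of all faces of $\K$ other than the facets in $\Hit$.

A \Defn{weight} is a tuple $w = (w_1,\dots,w_n)$ of probability distributions
on $V$. We set
\[
    w(\Hit) \ := \ \sum_{\sigma \in \Hit} \prod_{i=1}^n w_i(\sigma_i),
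\]
and we let $\K(w) \subseteq \K$ be the subcomplex induced on the vertices
$(i,v)$ with $w_i(v) > 0$. A finite group $G$ that acts on $V$ also acts on $\K$
and on weights, by $g(i,v) = (i,gv)$ and $(gw)_i(gv) = w_i(v)$. A
\Defn{$G$-map} is a continuous equivariant map. A \Defn{free $G$-complex} is a
finite simplicial complex with a simplicial action of $G$ that is free on its
geometric realization.

\begin{thm}\label{thm:avoid}
    Let $G$ be a finite group acting on $V$ and let $\Hit \subseteq V^n$ be
    $G$-invariant. Let $P$ be a free $G$-complex of dimension at most $n-1$, and
    let $y \mapsto w^y$ be a $G$-map from $P$ to the space of weights such that
    \[
        w^y(\Hit) \ < \ \frac{n!}{n^n} \qquad \text{for all } y \in P.
    \]
    Then there is a $G$-map $\psi : P \to \Av(\Hit)$ with
    $\psi(y) \in \K(w^y)$ for all $y \in P$.
\end{thm}

The proof takes up this section, and we keep the assumptions of
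Theorem~\ref{thm:avoid} throughout. The one deep result that we need is the
Lefschetz theorem for varieties that are not necessarily compact. The following
is the theorem in~\cite[Part~II, Sect.~1.1]{GM} in the case of a hyperplane and
a map with finite fibers; see also~\cite[\S 9]{FL}.

\begin{thm}[Goresky--MacPherson]\label{thm:GM}
    Let $Z$ be a smooth connected complex algebraic variety of dimension $n$ and
    let $h : Z \to \C\mathrm{P}^N$ be a morphism with finite fibers, not
    necessarily proper. Let $H_\delta$ be the $\delta$-neighborhood of a
    hyperplane $H$ in the Fubini--Study metric. For all sufficiently small
    $\delta > 0$, the pair $(Z, h^{-1}(H_\delta))$ is $(n-1)$-connected.
\end{thm}

We apply this to morphisms $h : Z \to \C^N$, with $H$ the hyperplane at
infinity. It then says that for all sufficiently large $T$ and all $k \le n-1$,
every map of a $k$-ball to $Z$ that sends the boundary into $\{\|h\| > T\}$ is
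homotopic, relative to the boundary, to a map into $\{\|h\| > T\}$.

The first step is to replace weights by colorings of a large grid. For an
integer $L$, a \Defn{labeling} is a tuple $\lambda = (\lambda_1,\dots,\lambda_n)$
of maps $\lambda_i : [L] \to V \cup \{\bullet\}$, where $\bullet$ stands for
`unlabeled'. A grid point $c \in [L]^n$ is \Defn{bad} if
$\lambda_i(c_i) = \bullet$ for some $i$ or if
$(\lambda_1(c_1),\dots,\lambda_n(c_n)) \in \Hit$. We write $\Bad(\lambda)$ for
the set of bad points. We write $\lambda \preceq \lambda'$ if $\lambda'$ agrees
with $\lambda$ wherever $\lambda$ is different from $\bullet$. In that case
$\Bad(\lambda') \subseteq \Bad(\lambda)$. The group $G$ acts on labelings through
their values, fixing $\bullet$, and $\Bad(g\lambda) = \Bad(\lambda)$.

\begin{lem}\label{lem:labelings}
    There are integers $L \ge \ell \ge 1$ and labelings $\lambda^y$, for
    $y \in P$, such that
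    \begin{enumerate}
        \item[\rm(i)] $\lambda^{gy} = g\lambda^y$ for all $g \in G$, and
            $\lambda^y \preceq \lambda^{y'}$ for all $y'$ close enough to $y$;
        \item[\rm(ii)] $\lambda^y_i$ takes a value $v \in V$ only if
            $w^y_i(v) > 0$;
        \item[\rm(iii)] every $\lambda^y_i$ labels at least $\ell$ elements of
            $[L]$, and $|\Bad(\lambda^y)| < \frac{n!}{n^n}\,\ell^n$.
    \end{enumerate}
\end{lem}
\begin{proof}
    Since $G^{*n}$ is $(n-2)$-connected and $P$ is free of dimension at most
    $n-1$, there is a $G$-map $P \to G^{*n}$. We write it as
    $y \mapsto \sum_j t_j(y)\,(j,g_j(y))$, where $g_j$ is defined and locally
    constant on $\{t_j > 0\}$.

    Fix a linear order on $[n] \times V$. For $y \in P$ and a color $i$, cut
    $[0,1]$ into consecutive intervals $I_{j,v}$, in this order, of lengths
    \[
        |I_{j,v}| \ = \ t_j(y)\, w_i^y\bigl(g_j(y)v\bigr).
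    \]
    The length is $0$ if $t_j(y) = 0$. These lengths add up to $1$ and are
    continuous in $y$. Set $\lambda^y_i(c) := g_j(y)v$ if $c/(L+1)$ lies in the
    interior of $I_{j,v}$, and $\lambda^y_i(c) := \bullet$ if it lies in the
    interior of no interval. Replacing $y$ by $gy$ leaves all lengths unchanged
    and multiplies every $g_j(y)$ by $g$. Together with continuity this
    gives~(i), and (ii) holds by construction.

    The value $\bullet$ occurs at most $n|V|$ times in $\lambda^y_i$, and we set
    $\ell := L - n|V|$. A label $v$ comes from at most $n$ intervals, of total
    length $w_i^y(v)$, so it occurs at most $(L+1)\,w_i^y(v) + n$ times.
    Therefore
    \[
        |\Bad(\lambda^y)| \ \le \ w^y(\Hit)\,L^n + O(L^{n-1}),
    \]
    uniformly in $y$. By compactness $\max_y w^y(\Hit) < n!/n^n$, so (iii) holds
    for large $L$.
\end{proof}

We fix these labelings and regard $[L]$ as a subset of $\C$. For a labeling
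$\lambda$ and a point $z \in (\C \setminus [L])^n$, set
\[
    \rho(\lambda,z) \ := \ \min\Bigl( \{\tfrac13\} \cup
    \{\, \|z-c\|_\infty : c \in \Bad(\lambda) \,\} \Bigr) \ > \ 0.
\]
A vertex $(i,v)$ of $\K$ is \Defn{visible} from $(\lambda,z)$ if
$|z_i - c| < \rho(\lambda,z)$ for some $c \in [L]$ with $\lambda_i(c) = v$. This
is an open condition on $z$. A vertex remains visible if $\lambda$ is replaced
by some $\lambda' \succeq \lambda$, because $\rho$ can only grow. Moreover,
$(i,v)$ is visible from $(\lambda,z)$ if and only if $(i,gv)$ is visible from
$(g\lambda,z)$.

\begin{prop}\label{prop:visible}
    The vertices visible from $(\lambda,z)$ form a face of $\Av(\Hit)$, possibly
    the empty one.
\end{prop}
\begin{proof}
    As $\rho \le \frac13$, at most one vertex of each color is visible. If the
    visible vertices formed a facet in $\Hit$, there would be a bad point $c$
    with $\|z-c\|_\infty < \rho(\lambda,z)$, contrary to the definition of
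    $\rho$.
\end{proof}

It remains to find a family of points $z$ from which something is visible. The
next lemma provides a rational map that detects such points. This is where the
constant $n!/n^n$ enters.

\begin{lem}\label{lem:polynomial}
    Let $\lambda = \lambda^y$ for some $y \in P$. There is a nonzero rational
    function $f_\lambda$, regular on $(\C \setminus [L])^n$, such that the map
    \[
        h_\lambda(z) \ := \ f_\lambda(z) \cdot (1,z_1,\dots,z_n)
    \]
    is bounded on the set of all $z \in (\C \setminus [L])^n$ for which no
    vertex is visible from $(\lambda,z)$.
\end{lem}
\begin{proof}
    For an integer $M \ge 1$, the polynomials in $z_1,\dots,z_n$ of degree less
    than $M\ell$ in each variable form a space of dimension $M^n\ell^n$.
    Vanishing to order at least $Mn$ at a given point amounts to
    \[
        \binom{Mn+n-1}{n} \ = \ \frac{n^n}{n!}\,M^n + O(M^{n-1})
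    \]
    linear conditions. By Lemma~\ref{lem:labelings}(iii), for large $M$ there is
    a polynomial $R \neq 0$ in this space that vanishes to order at least $Mn$
    at every bad point. Define
    \[
        Q_i(t) \ := \prod_{c\,:\,\lambda_i(c) \neq \bullet} (t-c)^M
        \qquad\text{and}\qquad
        f_\lambda(z) \ := \ \frac{R(z)}{Q_1(z_1) \cdots Q_n(z_n)}.
    \]
    Suppose that no vertex is visible from $(\lambda,z)$. This means that each
    $z_i$ has distance at least $\rho = \rho(\lambda,z)$ from all roots of
    $Q_i$. There are two cases.

    Assume that $\rho = \frac13$. Every coordinate of $h_\lambda$ is a fixed
    linear combination of products $\prod_i z_i^{k_i}/Q_i(z_i)$ with
    $k_i \le M\ell \le \deg Q_i$. Each factor is a rational function of one
    variable without a pole at infinity, so it is bounded at distance at least
    $\frac13$ from the roots of $Q_i$.

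    Assume that $\rho < \frac13$. Then $\|z-c\|_\infty = \rho$ for some bad
    point $c$. Taylor expansion at $c$ gives $|R(z)| \le A\rho^{Mn}$ with a
    constant $A$ that does not depend on $z$. All roots of $Q_i$ other than
    $c_i$ have distance at least $\frac23$ from $z_i$, and hence
    $|Q_i(z_i)| \ge \rho^M (\frac23)^{ML}$. The powers of $\rho$ cancel, so
    $|f_\lambda(z)| \le A(\frac32)^{nML}$. Since $\|z\|_\infty \le L+1$, the
    claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
    Only finitely many labelings occur among the $\lambda^y$. The condition in
    Lemma~\ref{lem:polynomial} is the same for $\lambda$ and $g\lambda$, so we
    may choose the functions with $f_{g\lambda} = f_\lambda$. Let $T_0$ be a
    common bound in that lemma: if $\|h_\lambda(z)\| > T_0$, then some vertex is
    visible from $(\lambda,z)$. Let $Z$ be the set of
    $z \in (\C \setminus [L])^n$ at which no $f_\lambda$ vanishes. This is the
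    complement of a hypersurface in $\C^n$ and hence a smooth connected variety
    of dimension $n$. Every $h_\lambda$ is injective on $Z$, as $z_1,\dots,z_n$
    are ratios of its coordinates.

    By Lemma~\ref{lem:labelings}(i), the sets
    $\{ y' : \lambda^y \preceq \lambda^{y'} \}$ form an open cover of $P$. After
    repeated barycentric subdivision of $P$, the closed star of every vertex
    lies in one of them. For each vertex $a$ of $P$ we can thus choose a
    labeling $\mu^a$ among the $\lambda^y$ such that
    \begin{equation}\label{eq:star}
        \mu^a \ \preceq \ \lambda^{y} \qquad
        \text{for all $y$ in the closed star of $a$.}
    \end{equation}
    As $G$ acts freely on the vertices, we can arrange that
    $\mu^{ga} = g\mu^a$. For a simplex $S$ of $P$, set
    \[
        Z_S \ := \ \Bigl\{ z \in Z :
        \sum_{a \in S} \|h_{\mu^a}(z)\|^2 > T^2 \Bigr\},
    \]
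    where the sum runs over the vertices of $S$. Then $Z_{gS} = Z_S$, and
    $Z_{S'} \subseteq Z_S$ whenever $S'$ is a face of $S$. We apply
    Theorem~\ref{thm:GM} to the finitely many injective morphisms
    $(h_{\mu^a})_{a \in S}$ and fix $T \ge \sqrt{n}\,T_0$ so large that all
    pairs $(Z,Z_S)$ are $(n-1)$-connected.

    We claim that there is a continuous map $\zeta : P \to Z$ with
    \begin{equation}\label{eq:zeta}
        \zeta(gy) = \zeta(y) \qquad\text{and}\qquad \zeta(S) \subseteq Z_S
    \end{equation}
    for all $g \in G$, all $y \in P$, and all closed simplices $S$. Start with a
    constant map. Suppose that $\zeta$ is invariant, is defined on all of $P$,
    and satisfies $\zeta(S) \subseteq Z_S$ for all simplices of dimension less
    than $k$, where $0 \le k \le n-1$. For a $k$-simplex $S$ we then have
    $\zeta(\partial S) \subseteq Z_S$. Hence $\zeta|_S$ is homotopic, relative
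    to $\partial S$, to a map into $Z_S$. Choose such a homotopy for one simplex
    in each orbit. These orbits are the $k$-cells of the CW complex $P/G$, and
    the homotopies extend to all of $P/G$ by the homotopy extension property.
    The resulting map satisfies the condition up to dimension $k$. Since
    $\dim P \le n-1$, the claim follows by induction.

    For every vertex $(i,v)$ of $\K$, let
    \[
        U_{i,v} \ := \ \{\, y \in P : (i,v) \text{ is visible from }
        (\lambda^y,\zeta(y)) \,\}.
    \]
    These sets are open by Lemma~\ref{lem:labelings}(i) and the continuity of
    $\zeta$, and they satisfy $gU_{i,v} = U_{i,gv}$. They also cover $P$.
    Indeed, let $y$ lie in the simplex $S$, which has at most $n$ vertices.
    By~\eqref{eq:zeta}, one of these vertices $a$ has
    $\|h_{\mu^a}(\zeta(y))\| > T_0$. So some vertex of $\K$ is visible from
    $(\mu^a,\zeta(y))$, and by~\eqref{eq:star} it is visible from
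    $(\lambda^y,\zeta(y))$.

    Choose a $G$-invariant metric on $P$ and let
    $\varphi_{i,v}(y) := \min\{1, \dist(y, P \setminus U_{i,v})\}$, where the
    distance to the empty set is infinite. Then
    \[
        \psi(y) \ := \ \frac{\sum_{i,v} \varphi_{i,v}(y)\,(i,v)}
        {\sum_{i,v} \varphi_{i,v}(y)}
    \]
    is continuous and equivariant, and $\psi(y)$ is supported on the vertices
    visible from $(\lambda^y,\zeta(y))$. These form a face of $\Av(\Hit)$ by
    Proposition~\ref{prop:visible} and a face of $\K(w^y)$ by
    Lemma~\ref{lem:labelings}(ii).
\end{proof}

\section{From avoiding complexes to lower bounds on depth}\label{sec:depth}

In this section $G = (\Z_p)^k$ has order $q$, and $W$ is a real representation
of $G$ with an invariant inner product. We write $W^G$ for the subspace of fixed
vectors. We play Theorem~\ref{thm:avoid} against the following lemma. For
$W^G = 0$ it is the Borsuk--Ulam theorem of \"Ozaydin~\cite{Ozaydin} and
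Volovikov~\cite{Volovikov}. The general case follows from the same Euler class
computation, which we recall.

\begin{lem}\label{lem:BU}
    Let $B$ be the closed unit ball of $W^G$, let $m = \dim W - \dim W^G$, and
    let $E = G^{*(m+1)}$. Let $f : B \times E \to W$ be a $G$-map such that
    $f(u,x)$ is not a negative multiple of $u$ whenever $\|u\| = 1$. Then $f$
    has a zero.
\end{lem}
\begin{proof}
    All cohomology has coefficients in $\F_p$. The orthogonal complement $W'$ of
    $W^G$ is a sum of nontrivial one-dimensional representations, real for
    $p = 2$ and complex for odd $p$. Its Euler class in $H^m(BG)$ is thus a
    product of nonzero linear forms in a polynomial subring of $H^*(BG)$, and
    so it is nonzero. Since $E$ is free and $(m-1)$-connected, the map
    $H^m(BG) \to H^m(E/G)$ is injective. Hence the vector bundle
    $\xi = (E \times W')/G$ over $E/G$ has Euler class $e(\xi) \neq 0$.

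    Both $f$ and $f_0(u,x) := u$ are sections of the bundle $W^G \oplus \xi$
    over $B \times E/G$. Suppose that $f$ has no zero. By assumption, the linear
    homotopy from $f$ to $f_0$ has no zero on $\partial B \times E/G$. So the
    two sections pull back the Thom class to the same element of
    $H^{\dim W}(B \times E/G,\, \partial B \times E/G)$. For $f$ this element is
    zero. For $f_0$ it is the cross product of a generator of
    $H^{\dim B}(B,\partial B)$ with $e(\xi)$, which is nonzero by the K\"unneth
    formula. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
    Let $V = G$, so that $\K = G^{*n}$, and let $\Hit$ be the set of facets that
    contain a zero of $\Phi$. This set is $G$-invariant. Suppose that
    $|\Hit| < \frac{n!}{n^n}\,q^n$.

    We first remove the zeros on the $(n-2)$-skeleton. Let $\delta > 0$ be the
    minimum of $\|\Phi\|$ on the union of the facets outside $\Hit$. Pass to an
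    iterated barycentric subdivision of $\K$ on whose simplices $\Phi$ varies by
    less than $\delta/2$. Move the images of its vertices equivariantly by less
    than $\delta/2$ and extend affinely. This gives a $G$-map $\Phi'$ with
    $\|\Phi' - \Phi\| < \delta$. The vertices of a simplex of the subdivision
    lie in distinct free orbits, so their images can be moved independently. For
    a generic choice, the images are linearly independent for every simplex with
    at most $n-1$ vertices. Then $\Phi'$ has no zero on $\Av(\Hit)$.

    Now apply Theorem~\ref{thm:avoid} to $P = G^{*n}$, with every $w_i^y$ the
    uniform distribution. It yields a $G$-map $\psi : G^{*n} \to \Av(\Hit)$. The
    $G$-map $\Phi' \circ \psi : G^{*n} \to W$ has no zero, which contradicts
    Lemma~\ref{lem:BU} with $W^G = 0$ and $m = n-1$.

    The statement about orbits is the case in which $\Phi(i,g) = g x_i$ and
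    $\Phi$ is affine on simplices.
\end{proof}

When $W^G \neq 0$, symmetry alone no longer forces a zero, and we use convexity
as well. As in~\cite{ABPPPS}, we view a \Defn{colorful configuration} as a map
$C : \K \to W$ that is affine on simplices, where $\dim W = n-1$. It is in
\Defn{relative general position} if it has no zero on the $(n-2)$-skeleton of
$\K$. We write $\Hit(C)$ for the set of facets that contain a zero.

\begin{thm}\label{thm:invariant}
    Let $G = (\Z_p)^k$ act on $V$, and let $C : V^{*n} \to W$ be an equivariant
    colorful configuration in relative general position with
    $\sum_{v \in V} C(i,v) = 0$ for every color $i$. Then there is a
    $G$-invariant weight $w$ with $w(\Hit(C)) \ge n!/n^n$.
\end{thm}
\begin{proof}
    Set $\Hit = \Hit(C)$. By relative general position, the minimum $\delta$ of
    $\|C\|$ on $\Av(\Hit)$ is positive. Let $B$ and $E$ be as in
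    Lemma~\ref{lem:BU}. For $u \in B$, let $w_i^u$ be the probability
    distribution on $V$ proportional to
    \[
        v \ \mapsto \ \max\bigl\{ 0,\ \tfrac{\delta}{2} +
        \langle u, C(i,v) \rangle \bigr\}.
    \]
    This function is not identically zero, because the numbers
    $\langle u, C(i,v) \rangle$ sum to zero over $v \in V$. The weight $w^u$ is
    continuous in $u$, and it is $G$-invariant because $u$ is a fixed vector.

    Suppose that $w^u(\Hit) < n!/n^n$ for all $u \in B$. The space
    $P = B \times E$ can be triangulated as a free $G$-complex, and its
    dimension is $\dim W = n-1$. Theorem~\ref{thm:avoid} gives a $G$-map
    $\psi : B \times E \to \Av(\Hit)$ with $\psi(u,x) \in \K(w^u)$. Since $C$ is
    affine on simplices, $f := C \circ \psi$ satisfies
    \[
        \|f(u,x)\| \ \ge \ \delta \qquad\text{and}\qquad
        \langle u, f(u,x) \rangle \ > \ -\tfrac{\delta}{2}.
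    \]
    Thus $f$ has no zero, and for $\|u\| = 1$ the vector $f(u,x)$ is not a
    negative multiple of $u$. This contradicts Lemma~\ref{lem:BU}.
\end{proof}

\section{Tverberg partitions and necklace splittings}\label{sec:tverberg}

We will use two elementary estimates. Passing from $j$ to $j+1$ multiplies
$j!/j^j$ by $(1+1/j)^{-j} > 1/e$. Hence
\begin{equation}\label{eq:ratio}
    \frac{n!}{n^n} \ \ge \ \frac{q!}{q^q}\, e^{-(n-q)}
    \qquad \text{for } 1 \le q \le n.
\end{equation}
Also, Stirling's bound $r! \le e\sqrt{r}\,(r/e)^r$ can be written as
\begin{equation}\label{eq:stirling}
    \Bigl(\frac{r}{e}\Bigr)^{r-1} \ \ge \ \frac{(r-1)!}{\sqrt{r}}.
\end{equation}

Let $n = (r-1)(d+1)+1$ and let $V$ be a set of $r$ labels. We recall the usual
test map of a continuous map $f : \Delta_{n-1} \to \R^d$. It takes values in
\[
    W \ := \ \Bigl\{ (m_v)_{v \in V} \in (\R^{d+1})^V : \sum_{v} m_v = 0 \Bigr\},
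\]
a space of dimension $n-1$. Let $b_1,\dots,b_n$ be the vertices of
$\Delta_{n-1}$. For $x = \sum_i t_i\,(i,v_i) \in \K$ and $v \in V$, set
\[
    \tau_v \ := \sum_{i\,:\,v_i = v} t_i, \qquad
    x_v \ := \ \frac{1}{\tau_v} \sum_{i\,:\,v_i = v} t_i b_i, \qquad
    m_v \ := \ \tau_v \cdot (f(x_v),1),
\]
with $m_v := 0$ if $\tau_v = 0$. Let $\Phi_f(x)$ be the orthogonal projection of
$(m_v)_{v \in V}$ to $W$. The map $\Phi_f : \K \to W$ is continuous and commutes
with all permutations of $V$. It vanishes at $x$ if and only if $\tau_v = 1/r$
for all $v$ and all points $f(x_v)$ coincide. So a facet $\sigma \in V^n$
contains a zero exactly if the fibers of $\sigma : [n] \to V$ form a Tverberg
partition, and every Tverberg partition arises from $r!$ facets.

\begin{proof}[Proof of Theorem~\ref{thm:primepower}]
    Let $r = p^k$ and $V = G = (\Z_p)^k$. The action on $V$ is transitive, so
    $W^G = 0$. Theorem~\ref{thm:depth} and~\eqref{eq:ratio} give
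    \[
        \Tv(f) \ \ge \ \frac{n!}{n^n} \cdot \frac{r^n}{r!}
        \ \ge \ \Bigl(\frac{r}{e}\Bigr)^{n-r}.
    \]
    Since $n-r = (r-1)d$, this is the first inequality. The second one
    is~\eqref{eq:stirling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
    Let $X = \{a_1,\dots,a_n\} \subset \R^d$. A partition that is not a Tverberg
    partition keeps this property under small perturbations of $X$. We may
    therefore assume that $X$ is generic in the following standard sense
    (cf.~\cite[Sect.~1]{BB}): if $A_1,\dots,A_r \subseteq X$ are disjoint, have
    at most $d+1$ points each, and their affine hulls have a common point, then
    $\sum_j (d+1-|A_j|) \le d$. This inequality says that $\sum_j |A_j| \ge n$.
    By Carath\'eodory's theorem, any $r$ disjoint subsets of $X$ whose convex
    hulls have a common point therefore cover $X$ and have at most $d+1$ points
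    each.

    Let $q = p^k$ and $G = (\Z_p)^k$. Let $V$ be the disjoint union of $G$ and
    $s = r-q$ further labels, which are fixed by $G$. For the affine map $f$
    with $f(b_i) = a_i$, the test map $C = \Phi_f$ is affine on simplices. It is
    Sarkaria's configuration
    \[
        C(i,v) \ = \ \bigl(\mathbf{e}_v - \tfrac1r \mathbf{1}\bigr) \otimes (a_i,1),
    \]
    where $\mathbf{e}_v \in \R^V$ is a unit vector and $\mathbf{1}$ is the
    all-ones vector. Every color class sums to zero, and $C$ is in relative
    general position because $X$ is generic. Theorem~\ref{thm:invariant}
    provides a $G$-invariant weight $w$ with $w(\Hit(C)) \ge n!/n^n$.

    Draw $\sigma \in V^n$ at random, with independent coordinates distributed
    according to $w_1,\dots,w_n$. Fix a Tverberg partition $\Pi$. We bound the
    probability that the fibers of $\sigma$ form $\Pi$. To this end, condition
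    on the set $I = \{ i : \sigma_i \in G \}$ and on the labels outside $I$. As
    $w$ is $G$-invariant, $\sigma|_I$ is then uniformly distributed on $G^I$.
    The conditional probability is zero unless $I$ is a union of $q$ parts of
    $\Pi$, and in that case it is at most $q!/q^{|I|}$. The other $s$ parts have
    at most $d+1$ points each, so
    \[
        |I| \ \ge \ n - s(d+1) \ = \ q + (q-1)d.
    \]
    Summing over all Tverberg partitions yields
    \[
        \frac{n!}{n^n} \ \le \ w(\Hit(C)) \ \le \
        \Tv(X) \cdot \frac{q!}{q^{\,q+(q-1)d}}.
    \]
    By~\eqref{eq:ratio} and $n-q = (r-1)d+s$, we obtain
    $\Tv(X) \ge q^{(q-1)d}\,e^{-(r-1)d-s}$.

    For the second inequality, note that the derivative of $(t-1)\log t$ is at
    most $1 + \log r$ on $[q,r]$. Hence $q^{q-1} \ge r^{r-1}(er)^{-s}$. It
    remains to use $e^{-s} \ge e^{-sd}$ and~\eqref{eq:stirling}.
\end{proof}

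Corollary~\ref{cor:asymptotic} follows by taking for $q$ the largest prime not
exceeding $r$, so that $s = O(r^{0.525})$ by~\cite{BHP}.

The same method counts fair splittings of necklaces~\cite{Alon}, a problem for
which~\cite{VZ,HellPrimePower} give bounds analogous to~\eqref{eq:VZ}. Let
$\mu_1,\dots,\mu_d$ be probability measures on $[0,1]$ without atoms, and now
let $n = (r-1)d+1$. Call $\sigma \in [r]^n$ \Defn{fair} if $[0,1]$ can be cut
into $n$ consecutive intervals, possibly of length zero, such that handing the
$i$-th interval to thief $\sigma_i$ gives each of the $r$ thieves exactly $1/r$
of every measure. If the measures are supported on $d$ disjoint intervals, each
of these intervals needs $r-1$ cuts, and exactly $r!\,((r-1)!)^{d-1}$
assignments are fair.

\begin{cor}
    If $r$ is a prime power, then for any measures $\mu_1,\dots,\mu_d$ as above
    at least $r!\,((r-1)!/\sqrt{r})^{d-1}$ assignments are fair.
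\end{cor}
\begin{proof}
    Identify the thieves with $G = (\Z_p)^k$. A point $\sum_i t_i\,(i,v_i)$ of
    $G^{*n}$ describes intervals of lengths $t_1,\dots,t_n$ together with their
    owners. Recording, for each thief and each measure, the share minus $1/r$
    defines a $G$-map to a representation of dimension $(r-1)d = n-1$ without
    nonzero fixed vectors. A facet contains a zero exactly if it is fair. As
    $n-r = (r-1)(d-1)$, the bound follows from Theorem~\ref{thm:depth},
    \eqref{eq:ratio}, and~\eqref{eq:stirling}.
\end{proof}

Example~\ref{ex:tight} shows that the constant $n!/n^n$ in
Theorems~\ref{thm:depth} and~\ref{thm:avoid} cannot be increased when $n$ is a
prime power. That example has at least as many labels as colors, while in
Tverberg's theorem there are about $d+1$ times as many colors as labels. Our
argument does not take advantage of this, and it leaves two questions.

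\begin{quest}
    For prime powers $r$, can the factor $\sqrt{r}$ in
    Theorem~\ref{thm:primepower} be removed, or at least be replaced by an
    absolute constant?
\end{quest}

\begin{quest}
    For fixed $d$, is the ratio $((r-1)!)^d/\Tv_r(d)$ bounded by a polynomial in
    $r$ also when $r$ is far from every prime power?
\end{quest}

\begin{thebibliography}{99}

\bibitem{ABPPPS}
K.~Adiprasito, P.~Brinkmann, A.~Padrol, P.~Pat\'ak, Z.~Pat\'akov\'a, and
R.~Sanyal, \emph{Colorful simplicial depth, Minkowski sums, and generalized Gale
transforms}, Int. Math. Res. Not. (2019); arXiv:1607.00347.

\bibitem{Alon}
N.~Alon, \emph{Splitting necklaces}, Adv. Math. 63 (1987), 247--253.

\bibitem{BHP}
R.~C. Baker, G.~Harman, and J.~Pintz, \emph{The difference between consecutive
primes, II}, Proc. London Math. Soc. 83 (2001), 532--562.

\bibitem{Barany}
I.~B\'ar\'any, \emph{A generalization of Carath\'eodory's theorem}, Discrete
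Math. 40 (1982), 141--152.

\bibitem{BS}
I.~B\'ar\'any and P.~Sober\'on, \emph{Tverberg's theorem is 50 years old: a
survey}, Bull. Amer. Math. Soc. 55 (2018), 459--492.

\bibitem{BB}
M.~Blagojevi\'c and P.~V.~M. Blagojevi\'c, \emph{The number of Tverberg
partitions beyond prime powers}, arXiv:2610.32086 (2026).

\bibitem{BFZ}
P.~V.~M. Blagojevi\'c, F.~Frick, and G.~M. Ziegler, \emph{Barycenters of
polytope skeleta and counterexamples to the topological Tverberg conjecture, via
constraints}, J. Eur. Math. Soc. 21 (2019), 2107--2116.

\bibitem{BLN}
B.~Bukh, P.-S. Loh, and G.~Nivasch, \emph{Classifying unavoidable Tverberg
partitions}, J. Comput. Geom. 8 (2017), 174--205.

\bibitem{DHST}
A.~Deza, S.~Huang, T.~Stephen, and T.~Terlaky, \emph{Colourful simplicial
depth}, Discrete Comput. Geom. 35 (2006), 597--615.

\bibitem{DKSS}
Z.~Dvir, S.~Kopparty, S.~Saraf, and M.~Sudan, \emph{Extensions to the method of
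multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput.
42 (2013), 2305--2328.

\bibitem{FL}
W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in
algebraic geometry}, in Algebraic Geometry, Lecture Notes in Math. 862,
Springer, 1981, 26--92.

\bibitem{GM}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem{Gromov}
M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2: from
combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. 20
(2010), 416--526.

\bibitem{HellPrimePower}
S.~Hell, \emph{On the number of Tverberg partitions in the prime power case},
European J. Combin. 28 (2007), 347--355.

\bibitem{HellBirch}
S.~Hell, \emph{On the number of Birch partitions}, Discrete Comput. Geom. 40
(2008), 586--594.

\bibitem{HellConstraints}
S.~Hell, \emph{Tverberg's theorem with constraints}, J. Combin. Theory Ser. A
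115 (2008), 1402--1416.

\bibitem{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem{Ozaydin}
M.~\"Ozaydin, \emph{Equivariant maps for the symmetric group}, preprint,
University of Wisconsin--Madison, 1987.

\bibitem{Payne}
S.~Payne, \emph{Boundary complexes and weight filtrations}, Michigan Math. J. 62
(2013), 293--322.

\bibitem{Sarkaria}
K.~S. Sarkaria, \emph{Tverberg's theorem via number fields}, Israel J. Math. 79
(1992), 317--320.

\bibitem{Sarrabezolles}
P.~Sarrabezolles, \emph{The colourful simplicial depth conjecture}, J. Combin.
Theory Ser. A 130 (2015), 119--128.

\bibitem{Sierksma}
G.~Sierksma, \emph{Convexity without linearity; the Dutch cheese problem},
mimeographed notes, Groningen, 1979.

\bibitem{Soberon}
P.~Sober\'on, \emph{An elementary proof of Sierksma's conjecture for seven
points in the plane}, arXiv:2604.18485 (2026).

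\bibitem{Tverberg}
H.~Tverberg, \emph{A generalization of Radon's theorem}, J. London Math. Soc. 41
(1966), 123--128.

\bibitem{Volovikov}
A.~Yu. Volovikov, \emph{On a topological generalization of the Tverberg
theorem}, Math. Notes 59 (1996), 324--326.

\bibitem{VZ}
A.~Vu\'ci\'c and R.~T. \v{Z}ivaljevi\'c, \emph{Note on a conjecture of
Sierksma}, Discrete Comput. Geom. 9 (1993), 339--349.

\bibitem{White}
M.~J. White, \emph{On Tverberg partitions}, Israel J. Math. 219 (2017),
549--553.

\end{thebibliography}

\end{document}
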